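\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\bZ{\boldsymbol{Z}}
\def\cL{\mathcal{L}}
\def\cJ{\mathcal{J}}
\def\cA{\mathcal{A}}
\def\hth{\hat\theta_n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

\title{\bf Estimation and prediction of Gaussian processes with analytic covariance models under fixed domain asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop likelihood theory for Gaussian processes with analytic covariance function, observed without error at $n$ sites in a bounded subset of $\R^d$. The models are specified through the tail of the spectral density. The leading example is the generalized Cauchy model with smoothness $\delta=2$, also called rational quadratic, with or without long memory and geometric anisotropy. There are three groups of results.

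The first quantifies how fast two Gaussian measures in the class become orthogonal.

The second concerns the joint maximum likelihood estimator. In the isotropic Cauchy model, all three parameters are estimated consistently from every design in every dimension. In the whole class, the estimator is asymptotically normal and efficient. This holds for every design if $d=1$, and under a mild condition, met by grids and random samples, if $d\ge2$. In the Cauchy model the rates are $n^{-1/2-1/d}$ for the scale, $n^{-1/2}$ for the long memory parameter and $n^{-1/2}\log n$ for the variance.

The third shows that kriging with the estimated parameters is asymptotically efficient and reports the correct mean square error, whereas any fixed wrong scale gives diverging predictive distributions.

As an illustration, we compute the asymptotic covariance matrix on the line explicitly, in terms of the limiting distribution of the sites.
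\end{abstract}

\section{Introduction}

A Gaussian process model is normally used in two stages. Its covariance parameters are fitted to one realization by maximum likelihood (ML), and the fitted model is then used for kriging. When the sampling region grows, ML estimation is covered by a general theory \citep{MM}. When the observations accumulate in a bounded region, that is under fixed domain asymptotics, the outcome depends on the covariance model and above all on its smoothness.

Models of finite smoothness are now well understood. For the Mat\'ern model with known smoothness and $d\le3$, only one combination of variance and scale can be estimated consistently \citep{Zhang}, and its ML estimator is asymptotically normal at rate $n^{-1/2}$ \citep{DZM,WL,KS}. \citet{BFFP} treat the generalized Wendland model. \citet{BF} treat the generalized Cauchy (GC) model of \citet{GS},
\[
{\cal C}_{\delta,\lambda,\gamma,\sigma^2}(r)=\sigma^2\{1+(r/\gamma)^\delta\}^{-\lambda/\delta},
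\]
for $d/2<\delta<2$. They show that only $\sigma^2\lambda/\gamma^\delta$ is estimable, so that the long memory parameter $\lambda$ cannot be learned. Recently \citet{Cas} gave a unified efficiency theory for spectral densities with a power law tail; see also \citet{SW}.

Analytic covariances lie outside these results. \citet{BF} leave the case $\delta=2$ open, and \citet{Cas} excludes spectral densities that decay faster than any power. Yet the rational quadratic model ${\cal C}_{2,\lambda,\gamma,\sigma^2}$ and its squared exponential limit are standard in machine learning and computer experiments \citep{RW}. Parameters of analytic models are known to be identifiable from a path on an open set \citep{Stein99,QL}, but the work on estimation concerns the squared exponential model. \citet{LL} prove consistency of sieve ML estimators on a lattice. \citet{XS} study ML for deterministic responses. \citet{Loh} constructs consistent estimators, not based on the likelihood, from scattered data. \citet{QBL} prove asymptotic normality of ML in the presence of measurement error, where variance and scale have logarithmic rates. We know of no published limit distribution for the joint ML estimator of an analytic model from exact observations.

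As for prediction, the classical justification of kriging with a wrong model is that the wrong and the true Gaussian measures are equivalent \citep{Stein88}; \citet{PY} extend this to estimated models through contiguity. In the analytic models studied here no fixed wrong scale is equivalent to the true one. The quality of the prediction therefore rests on the precision of the estimator.

In this paper we give a theory of estimation and prediction for a class of analytic models, containing the Cauchy model for all $\lambda>0$. First, we bound the Hellinger affinity between two members of the class (Theorem~\ref{sep}). Second, we prove that the global ML estimator of all the parameters is strongly consistent (Theorem~\ref{cons}), asymptotically normal and efficient (Theorem~\ref{clt}). The scale, which is not estimable at all when $d/2<\delta<2$, is estimated faster than $n^{-1/2}$ when $\delta=2$. The long memory parameter is estimated at the usual rate from an arbitrarily small window. Third, we show that plug-in kriging is asymptotically exact (Theorem~\ref{pred}).

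The proofs never invert the covariance matrix explicitly. We identify linear combinations of the data with exponential sums in the frequency variable, and find out where these sums can and cannot concentrate. The main outside tools are Tur\'an's lemma \citep{Naz} and the discrete Remez inequality of \citet{Yom}. The passage from Hellinger bounds to the ML estimator follows the standard route of \citet{WS}.

Section 2 introduces the models and the designs. Section 3 studies orthogonality of Gaussian measures, Section 4 ML estimation and Section 5 prediction. Section 6 computes the asymptotic covariance on the line, and Section 7 lists what remains open.

\section{Generalized Cauchy and other analytic covariance models}

Let $Z$ be a zero mean stationary Gaussian process on $\R^d$, with law $P_\theta$ and covariance function $\int e^{i\omega\cdot s}f_\theta(\omega)\,d\omega$. We consider spectral densities
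\begin{equation}\label{model}
f_\theta(\omega)=e^{\tau}a_\eta(\omega)^\beta\exp\{-a_\eta(\omega)+r_{\beta,\eta}(\omega)\},\qquad\theta=(\tau,\beta,\eta),
\end{equation}
where $\tau\in\R$ and $(\beta,\eta)$ lies in an open convex set $U\subset\R\times\R^q$. We call $\eta$ the scale parameter, and assume the following.
\begin{itemize}
\item[(A1)] The function $a_\eta$ is even, positively homogeneous of a fixed degree $\alpha\ge1$, and positive off the origin. The map $\eta\mapsto a_\eta$, with values in the continuous functions on the unit sphere, is $C^3$ and one-to-one, and its derivative is one-to-one at every point.
\item[(A2)] The function $r_{\beta,\eta}$ is even in $\omega$ and $C^3$ in $(\beta,\eta)$. On each compact subset of $U$, for some $c,C,\epsilon_0>0$, its derivatives in $(\beta,\eta)$ of order $0,\dots,3$ are bounded by $C|\omega|^{-\epsilon_0}$ for $|\omega|\ge1$ and by $C(1+|\log|\omega||)^C$ for $|\omega|\le1$. Moreover $c\le e^{-\tau}f_\theta(\omega)\le C|\omega|^{\epsilon_0-d}$ for $|\omega|\le1$.
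\end{itemize}
The parameter space is $\Theta=\R\times\Theta'$ with $\Theta'\subset U$ compact, so the variance is unrestricted. The true value is $\theta_0$. If $\beta$ is known, that coordinate is deleted everywhere and the proofs are unchanged. For $\tau=0$, uniformly on the convex hull of $\Theta'$,
\begin{equation}\label{fb}
ce^{-C|\omega|^\alpha}\le f_\theta(\omega)\le C(1+|\omega|^{\epsilon_0-d})e^{-c_0|\omega|^\alpha}.
\end{equation}

\begin{theo}\label{cauchy}
The Cauchy model $\sigma^2(1+|G^{-1}s|^2)^{-\lambda/2}$, with $\sigma^2>0$, $\lambda>0$ and $G$ symmetric positive definite, satisfies {\rm(A1)} and {\rm(A2)} with
\[
\alpha=1,\quad\eta=G,\quad a_\eta(\omega)=|G\omega|,\quad\beta=\frac{\lambda-d-1}2,\quad e^\tau=c_\lambda\sigma^2\det G,
\]
where $c_\lambda$ is smooth and positive. So does its isotropic submodel ${\cal C}_{2,\lambda,\gamma,\sigma^2}$, in which $G=\gamma I$ and $\eta=\gamma$.
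\end{theo}

\begin{proof}
Put $t=|G\omega|$ and $\nu=(\lambda-d)/2$. The spectral density is the classical expression
\[
\frac{2^{1-\lambda/2}\sigma^2\det G}{(2\pi)^{d/2}\Gamma(\lambda/2)}\,t^\nu{\cal K}_\nu(t),
\]
with ${\cal K}_\nu$ the modified Bessel function. This is \eqref{model} with $r=\log\{(2t/\pi)^{1/2}e^t{\cal K}_\nu(t)\}$. Condition (A1) holds because $G\mapsto G^2$ is a diffeomorphism of the positive definite matrices.

The derivatives of $\log t$ in $G$ are bounded, so for (A2) it suffices to differentiate $r$ in $\nu$ and $\log t$. As $t\to\infty$, we have $r=O(1/t)$ uniformly for bounded complex $\nu$ and $|\arg t|\le\pi/4$. Cauchy's estimates give the same bound for the derivatives. For bounded $t$, use $2{\cal K}_\nu(t)=\int_\R e^{\nu x-t\cosh x}dx$. This integral lies between $ct^{-|\nu|}$ and $Ct^{-|\nu|}(1+|\log t|)$, which gives the bounds on $f_\theta$ because $2\nu>-d$. The derivatives of its logarithm are polynomials in the joint moments of $x$ and $t\cosh x$ under the normalized integrand. At $|x|=\log(1/t)+y$, $y\ge0$, that density is at most $C\exp(|\nu|y-e^y/2)$. Hence the moments are bounded by powers of $1+|\log t|$.
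\end{proof}

Other members of the class have $\beta=0$ known. They include the hyperbolic secant covariance on the line, the separable model $\sigma^2\prod_j(1+s_j^2/\gamma_j^2)^{-1}$, and the anisotropic squared exponential model ($\alpha=2$).

After a change of units the domain is contained in $D=[-1,1]^d$. A \emph{design} $S_n$ is a set of $n$ distinct points of $D$. Designs need not be nested and need not fill $D$. Put
\[
N=n^{1/d},
\]
and let $M_n$ be the largest number of points of $S_n$ in a closed ball of radius $1/N$. If $d=1$, \emph{every} sequence of designs is called regular. If $d\ge2$, a sequence is \emph{regular} when
\begin{itemize}
\item[(D1)] for some $c>0$, $S_n$ contains at least $cn$ points with mutual distances at least $c/N$;
\item[(D2)] $M_n=O(n^\kappa)$ for some $\kappa<1/12$.
\end{itemize}
No minimal spacing is required. Both conditions hold if $M_n$ is bounded, as for grids and quasi-uniform designs. They hold almost surely for independent sites with a bounded density. In that case $M_n=O(\log n)$ by binomial tail bounds, and for small $c$ half of the sites have no neighbour within $c/N$ by the bounded differences inequality.

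From now on, $c$ and $C$ denote positive constants, and statements hold for $n\ge n_0$. These quantities may depend on the model, on $\Theta$, on $\theta_0$ and, where they are assumed, on the constants in (D1) and (D2). They do not depend on the design in any other way.

For a finite set $S\subset D$, let $V(S)$ be the complex span of the functions $\omega\mapsto e^{i\omega\cdot s}$, $s\in S$, and put $\|p\|_\theta^2=\int|p|^2f_\theta$. The Gram matrix of these functions is the covariance matrix $\Sigma_\theta$ of $Z$ on $S$. Write $p^*(T)=\sup_{|\omega|\le T}|p(\omega)|$. We say that $S$ has \emph{growth order} $k$ if, with $L=k^{1/\alpha}$,
\[
p^*(T)\le(2T/L)^k\,p^*(L)\qquad\text{for all }p\in V(S),\ T\ge L.
\]

\begin{lemma}\label{growth}
Let $S$ consist of an arbitrary design $S_n$ and at most one further point of $D$.
\begin{enumerate}
\item For $p\in V(S)$ and $\omega\in\R^d$, $|p(\omega)|^2\le Cn\int_{|\xi-\omega|\le2}|p(\xi)|^2d\xi$.
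\item $S$ has growth order $k=Cn$.
\item $S$ has growth order $k=CM_n^2N$ if $\alpha=1$, and $k=CM_n^2N\log n$ if $\alpha>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point 1 is a well-known averaging argument. For a ball $B$, let $K_B(\omega)$ be the supremum of $|p(\omega)|^2/\int_B|p|^2$ over $V(S)$. Then $\int_BK_B=\dim V(S)$. Since $V(S)$ is invariant under translations, for $|x|\le1$ we have $K_{B(\omega,2)}(\omega)\le K_{B(\omega-x,1)}(\omega)=K_{B(0,1)}(x)$. Now average over $x$.

For Point 2 we use Tur\'an's lemma \citep[see][]{Naz}. If $g(t)=\sum_{j=0}^nc_je^{i\lambda_jt}$ with real $\lambda_j$, and $I'\subset I$ are intervals, then $\sup_I|g|\le(C|I|/|I'|)^n\sup_{I'}|g|$ with an absolute constant $C$. Applied on lines through the origin, it gives $p^*(T)\le(CT/L)^np^*(L)$, which suffices.

For Point 3, a greedy colouring splits $S$ into $M=M_n+1$ classes, each with mutual distances at least $1/N$. Fix $0<h\le1$. We claim that data of modulus at most $1$ on a class can be interpolated by a sum $\sum_lb_le^{i\omega_l\cdot s}$ with
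\begin{equation}\label{interp}
|\omega_l|\le T_0:=CNh,\qquad\sum_l|b_l|\le A:=(C/h)^{CN}.
\end{equation}
The map $x(s)=(h^{-1}\sin hs_i)_{i\le d}$ sends $D$ into $D$ and shrinks distances by at most a factor $2$. Let $T_J$ be the Chebyshev polynomial of odd degree $J$, and put $\phi(x)=\{T_J(t)/(Jt)\}^{2d}$ with $t=|x|/(2\sqrt d)$. This is a polynomial in $x$ of degree at most $2dJ$, with $\phi(0)=1$ and $0\le\phi\le\min\{1,(Jt)^{-2d}\}$ for $t\le1$. If $x_j$ are the images of the points of the class, then $\sum_{j\ne i}\phi(x_i-x_j)\le C(N/J)^{2d}\le1/2$ for a suitable $J\le CN$. By diagonal dominance, the data are interpolated by $Q(x)=\sum_jy_j\phi(x-x_j)$ with $|y_j|\le2$. The polynomial $Q$ has degree at most $CN$ and is bounded by $2n$ on $D$, so its coefficients have absolute sum at most $e^{CN}$. Expanding $Q(x(s))$ proves \eqref{interp}.

Now let $T\ge2MT_0$ and $|\omega|\le T$. Let $g_j$ be such an interpolant of $e^{i\omega\cdot s/M}$ on the $j$th class. The product $\prod_{j\le M}\{e^{i\omega\cdot s/M}-g_j(s)\}$ vanishes on $S$. Expanding it gives $e^{i\omega\cdot s}=\sum_lb'_le^{i\omega'_l\cdot s}$ on $S$, where $\sum_l|b'_l|\le(1+A)^M$ and
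\[
|\omega'_l|\le\max_{1\le j\le M}\{(M-j)T/M+jT_0\}\le T\{1-1/(2M)\}.
\]
Thus $p(\omega)=\sum_lb'_lp(\omega'_l)$, and so $p^*(T)\le(1+A)^Mp^*(T-T/(2M))$. If $L\ge2MT_0$, at most $1+2M\log(T/L)$ iterations bring the radius below $L$. Hence $S$ has growth order $k$ whenever $k\ge2M^2\log(1+A)$ and $k^{1/\alpha}\ge2MT_0$. Take $h=1$ if $\alpha=1$, and $h=1/(MN)$ if $\alpha>1$.
\end{proof}

The next lemma describes the frequencies that a design cannot see.

\begin{lemma}\label{tails}
Let $S$ be as in Lemma~\ref{growth}, with growth order $k\ge N$. Let $\tau=0$, and let $p\in V(S)$ satisfy $\|p\|_\theta=1$. There is a constant $C_1$ with the following properties.
\begin{enumerate}
\item $|p(\omega)|^2f_\theta(\omega)\le e^{-c|\omega|^\alpha}$ whenever $|\omega|^\alpha\ge C_1k$.
\item With $\cA=\{\omega:|\omega|\ge n^{-C_1},\ |\omega|^\alpha\le C_1k\}$, for every fixed $j$,
\[
\int_{\cA^c}(1+|\omega|+|\log|\omega||)^j|p|^2f_\theta=O(n^{-10}).
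\]
\item Let $\alpha=1$ and $1\le t\le k$. If all derivatives of $p$ of order less than $J$ vanish at the origin, where $J\ge C_1\{\log n+t\log(ek/t)\}$, then $\int_{|\omega|\le t}|p|^2f_\theta\le e^{-J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Point 1 of Lemma~\ref{growth} and \eqref{fb},
\begin{equation}\label{ptw}
|p(\omega)|^2\le Cne^{C|\omega|^\alpha}.
\end{equation}
Hence $p^*(L)\le e^{Ck}$, and $|p(\omega)|\le e^{Ck}(2|\omega|/L)^k$ for $|\omega|\ge L$. Since $|\omega|^\alpha=k(|\omega|/L)^\alpha$, Point 1 follows from \eqref{fb}. Point 2 follows from Point 1 at high frequencies, and from \eqref{ptw} and \eqref{fb} at low ones, provided $C_1>11/\epsilon_0$.

For Point 3, fix a real unit vector $v$. The entire function $g(w)=p(wv)$ has exponential type at most $\sqrt d$ and is bounded on $\R$. The two bounds above give $\log|g(x)|\le C\log n+Ck\log(1+|x|/k)$ for real $x$. In each half-plane, $\log|g(w)|$ is at most $\sqrt d\,|{\rm Im}\,w|$ plus the Poisson integral of its boundary values. For $|w|\le3t$ this yields
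\[
\log|g(w)|\le C\log n+Ct+Ct\int_t^\infty\frac{k\log(1+x/k)}{x^2}\,dx\le C\{\log n+t\log(ek/t)\}.
\]
By Schwarz's lemma the bound on $|g|$ improves by the factor $3^{-J}$ on $|w|\le t$. So $|p|\le e^{-J}$ on $|\omega|\le t$ if $C_1$ is large, and $\int f_\theta\le C$ concludes the proof.
\end{proof}

The natural local coordinates are
\begin{equation}\label{u}
u=u_n(\theta)=\bigl(\tau-\tau_0+(\beta-\beta_0)\log N,\ \ \beta-\beta_0,\ \ N(\eta-\eta_0)\bigr).
\end{equation}
The first coordinate centres the amplitude at the frequencies seen by the data, as is done for power law spectra \citep{Cas}. Inequalities between matrices are in the sense of quadratic forms.

\begin{lemma}\label{deriv}
Let $\Sigma_\theta$ be the covariance matrix on a set $S$ as in Lemma~\ref{growth}. For every design and all $\theta,\theta'\in\Theta$,
\begin{equation}\label{lip}
\Sigma_\theta\le e^{Cn|\theta-\theta'|}\Sigma_{\theta'}.
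\end{equation}
For regular designs, put $B_n=(\log n)^C$ if $d=1$ and $B_n=M_n^2(\log n)^C$ if $d\ge2$. Then the derivatives in $u$ of order $j=1,2,3$ satisfy
\begin{equation}\label{db}
-CB_n^j\Sigma_\theta\le\partial_u^j\Sigma_\theta\le CB_n^j\Sigma_\theta
\end{equation}
on the convex hull of $\Theta$. By {\rm(D2)}, $B_n=O(n^{\kappa'})$ for some $\kappa'<1/6$.
\end{lemma}

\begin{proof}
Each derivative of $\Sigma_\theta$ is the matrix of the form $\int|p|^2\partial f_\theta$ on $V(S)$. By Point 2 of Lemma~\ref{tails}, it suffices to bound $|\partial f_\theta|/f_\theta$ on $\cA$. With $k=Cn$ we have $|\nabla_\theta\log f_\theta|\le Cn$ on $\cA$, and integration along a segment gives \eqref{lip}.

For \eqref{db}, use Point 2 of Lemma~\ref{growth} if $d=1$ and Point 3 if $d\ge2$. The term $a_\eta$ of $\log f_\theta$ is differentiated only through $N^{-1}\partial_\eta$. So the derivatives of $\log f_\theta$ in $u$, of order one to three, are at most $Ck/N+(\log n)^C\le CB_n$ on $\cA$.
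\end{proof}

\section{Orthogonality of Gaussian measures with analytic covariance models}

We first show that a regular design sees every frequency band of order $N^{1/\alpha}$. The starting point is that the kriging error is exponentially small, even far from the sites. Exponential bounds inside a well sampled domain go back to \citet{MN}.

We use the theorem of \citet{Yom}. It states that a real polynomial $Q$ of degree $k$ and a set $X\subset[0,1]^d$ satisfy $\sup_{[0,1]^d}|Q|\le(4d/w)^k\sup_X|Q|$ whenever $w>0$, where
\[
w=\sup_{\epsilon>0}\ \epsilon^d\Bigl\{{\rm Cov}(\epsilon,X)-C(d)\sum_{i<d}k^{d-i}\epsilon^{-i}\Bigr\}
\]
and ${\rm Cov}(\epsilon,X)$ is the covering number. In particular, if $X$ has at least $\varphi\epsilon^{-d}$ points with mutual distances at least $\epsilon$, then
\begin{equation}\label{remez}
\sup_{[0,1]^d}|Q|\le C^k\sup_X|Q|\qquad\text{for }k\le c/\epsilon,
\end{equation}
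where $c$ and $C$ depend only on $d$ and $\varphi$. We also use Chebyshev's inequality: a polynomial of degree $k$ bounded by $1$ on $[-1,1]^d$ is bounded by $(2|y|_\infty)^k$ at points $y$ outside this cube. Scalar inequalities extend to functions with values in a Hilbert space by taking inner products.

\begin{lemma}\label{approx}
Let the designs be regular and $\tau=0$. For every $K\ge1$ there is $c_K>0$ such that, with $m=\lfloor c_KN\rfloor$ and $L=m^{1/\alpha}$,
\[
\inf_{p\in V(S_n)}\|e^{i\omega\cdot s}-p\|_\theta\le e^{-Km}\qquad\text{for all }s\in\R^d\text{ with }|s|\le Km/L.
\]
\end{lemma}

\begin{proof}
Let $1\le m\le N$ be arbitrary for the moment, and put $\ell=m/L\ge1$. Let $R(z)$ be the component of $e^{i\omega\cdot z}$ orthogonal to $V(S_n)$ in $L^2(f_\theta)$. Since $\alpha\ge1$, we have $\ell|\omega|\le m+|\omega|^\alpha$. By \eqref{fb}, with $b=c_0/4$, the function $R$ is holomorphic in the tube $|{\rm Im}\,z|<b\ell$ and satisfies $\|R(z)\|_\theta\le e^{Cm}$ there. It vanishes on $S_n$. It suffices to show that
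\begin{equation}\label{small}
\|R(s)\|_\theta\le e^{Cm-c'N}\qquad\text{for real }|s|\le K\ell,
\end{equation}
with $c'>0$ depending on $K$ but not on $m$. We then take $c_K=\min\{1,c'/(C+K)\}$.

If $d=1$, division by a Blaschke product for the strip gives
\begin{equation}\label{blaschke}
\|R(z)\|_\theta\le e^{Cm}\prod_{j=1}^n\Bigl|\tanh\frac{\pi(z-s_j)}{4b\ell}\Bigr|.
\end{equation}
For real $|z|\le K\ell$ each factor is at most $\tanh\{\pi(K+1)/(4b)\}<1$, and \eqref{small} follows.

If $d\ge2$, divide $D$ into cubes of a small fixed side $2h$. One of them, with centre $s^*$, contains at least $cnh^d$ of the separated points in (D1). After rescaling, \eqref{remez} applies to this cube with $k=\lfloor chN\rfloor$ and with constants independent of $h$. Let $Q$ be the Taylor polynomial of $R$ of degree $k$ at $s^*$. For real $s$ with $|s-s^*|\le b\ell/2$, Cauchy's estimates give
\[
\|R(s)-Q(s)\|_\theta\le e^{Cm}\{|s-s^*|/(b\ell)\}^k.
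\]
Since $R$ vanishes at the sites, \eqref{remez} shows that $\|Q\|_\theta\le e^{Cm}(Ch/\ell)^k$ on the cube. Chebyshev's inequality then gives, for real $|s-s^*|\le h\ell$,
\[
\|R(s)\|_\theta\le e^{Cm}\{(2Ch)^k+(h/b)^k\}\le e^{Cm}2^{-k},
\]
once $h$ is fixed small enough.

For a real unit vector $v$, the function $w\mapsto\log\|R(s^*+\ell wv)\|_\theta$ is subharmonic in the strip $|{\rm Im}\,w|<b$. It is at most $Cm$ there, and at most $Cm-k\log2$ on $[-h,h]$. The harmonic measure of this segment is bounded below at real points with $|w|\le K+\sqrt d$. The two constants theorem gives \eqref{small}.
\end{proof}

\begin{lemma}\label{local}
Let the designs be regular and fix $\epsilon>0$. There is $c>0$ such that, with $m=\lfloor cN\rfloor$ and $L=m^{1/\alpha}$, the following holds for all $\theta\in\Theta$ and $1\le|\xi|\le2$. With $E=L(\xi+[-\epsilon,\epsilon]^d)$, the space $V(S_n)$ has a subspace of dimension at least $m^d/d!$ on which
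\[
\int_{E^c}|p|^2f_\theta\le e^{-m}\|p\|_\theta^2.
\]
\end{lemma}

\begin{proof}
We may take $\tau=0$. Let $K\ge\max(\sqrt d,1/\epsilon)$ and $y=K(\omega/L-\xi)$. Consider the space of functions
\[
g(\omega)=Q(y)\prod_{i=1}^d\Bigl(\frac{\sin y_i}{y_i}\Bigr)^{2m},\qquad\deg Q\le m.
\]
Its dimension is at least $m^d/d!$. Normalize $Q$ so that its maximum modulus on $[-1,1]^d$ is $1$. Then $|g|\le1$ on this cube, and $|g|\le(2/|y|_\infty)^m$ outside it by Chebyshev's inequality.

Markov's inequality gives $\int_{[-1,1]^d}|Q|^2\ge cm^{-2d}$, and $f_\theta\ge e^{-Cm}$ on $|\omega|\le3L$. Hence $\|g\|_\theta\ge e^{-C_2m}$ for $m\ge m_0(K)$, with $C_2$ independent of $K$. Fix $K$ so that $2/(K\epsilon)\le e^{-C_2-2}$. Since $|y|_\infty\ge K\epsilon$ outside $E$, we obtain
\[
\|g1_{E^c}\|_\theta\le Ce^{-2m}\|g\|_\theta.
\]

The norm of $g$ in $L^2(d\omega)$ is at most $C2^m(L/K)^{d/2}$. By the Paley--Wiener theorem, $g(\omega)=\int\psi(s)e^{i\omega\cdot s}ds$ with $\psi$ supported in $|s|_\infty\le2Km/L$. The Cauchy--Schwarz inequality gives $\int|\psi|\le Cm^{d/2}2^m\le3^m$. Choose $m$ by Lemma~\ref{approx}, applied with the constant $\max(2K\sqrt d,C_2+4)$. Then the projection $p$ of $g$ on $V(S_n)$ satisfies $\|g-p\|_\theta\le e^{-2m}\|g\|_\theta$. So the projection is one-to-one on our space, and its image has the required property.
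\end{proof}

Let $\Sigma_\theta$ now be the covariance matrix on $S_n$, and let $e^{x_1},\dots,e^{x_n}$ be the eigenvalues of $\Sigma_{\theta_0}^{-1}\Sigma_\theta$. The Hellinger affinity of the two laws of the data is $e^{-H_n(\theta)}$, where
\[
H_n(\theta)=\frac12\sum_{i=1}^n\log\cosh\frac{x_i}2\ge c\sum_{i=1}^n\Psi(|x_i|),\qquad\Psi(x)=\min(x,x^2).
\]
We call the model \emph{isotropic of Cauchy type} if $\eta=\gamma>0$ and $a_\eta(\omega)=\gamma|\omega|$.

\begin{theo}\label{sep}
Let $\theta\in\Theta$ and $u=u_n(\theta)$.
\begin{enumerate}
\item If the designs are regular and $|u|\ge1/n$, then at least $cn$ of the $|x_i|$ are at least $c|u|$. Hence $H_n(\theta)\ge cn\Psi(|u|)$.
\item If the model is isotropic of Cauchy type and $|\theta-\theta_0|\ge1/n$, then for every design
\[
H_n(\theta)\ge cn^{1/(9d^2)}\,\Psi(|\theta-\theta_0|/\log n).
\]
\end{enumerate}
\end{theo}

\begin{proof}
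Both parts use the following observation. Let $\{\theta_1,\theta_2\}=\{\theta_0,\theta\}$, and suppose that $f_{\theta_2}\ge e^bf_{\theta_1}$ on a set $E$. Let $W$ be a subspace of $V(S_n)$ on which $\int_{E^c}|p|^2f_{\theta_1}\le\zeta\|p\|_{\theta_1}^2$, with $\zeta\le1/2$. Then $\|p\|^2_{\theta_2}\ge e^{b-2\zeta}\|p\|_{\theta_1}^2$ on $W$. By the min-max principle, at least $\dim W$ of the $|x_i|$ are at least $b-2\zeta$.

\emph{Point 1.} For $m$ of order $N$ and $L=m^{1/\alpha}$, let $\tilde u$ be \eqref{u} with $m$ in place of $N$. Then $|\tilde u|\asymp|u|$. By homogeneity and (A2), uniformly for $1/2\le|x|\le3$,
\begin{equation}\label{ratio}
\log\frac{f_\theta}{f_{\theta_0}}(Lx)=\tilde u_1+\tilde u_2\log a_\eta(x)-|\tilde u_3|\frac{a_\eta(x)-a_{\eta_0}(x)}{|\eta-\eta_0|}+o(|\tilde u|).
\end{equation}
By (A1), the difference quotients in \eqref{ratio} lie in a compact set $\mathcal B$ of continuous homogeneous functions of degree $\alpha$, and $0\notin\mathcal B$. So the main term divided by $|\tilde u|$ belongs to the compact family
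\[
\{v_1+v_2\log a_\eta-v_3g:\ |v|=1,\ g\in\mathcal B,\ (\beta,\eta)\in\Theta'\},
\]
which does not depend on $m$. No member vanishes identically on $1\le|x|\le2$: on a ray where $g\ne0$, use the linear independence of $1$, $\log t$ and $t^\alpha$.

By compactness and equicontinuity there is a fixed $\epsilon>0$ such that each member has constant sign and modulus at least $2\epsilon$ on some cube $\xi+[-\epsilon,\epsilon]^d$ with $1\le|\xi|\le2$. Choose $m$ by Lemma~\ref{local} for this $\epsilon$. The observation applies with $b=\epsilon|\tilde u|$, $\zeta=e^{-m}=o(1/n)$ and $\dim W\ge cn$.

\emph{Point 2.} Take three subsets of $S_n$, of sizes
\[
n_1=\lfloor n^{1/(9d^2)}\rfloor,\qquad n_2=\lfloor n^{1/(3d)}\rfloor,\qquad n_3=n.
\]
The $i$th subset has growth order $Cn_i$. In its space $V$, let $W_i$ consist of the functions vanishing at the origin to order $J=\lfloor(n_i/2)^{1/d}\rfloor$. This imposes at most $J^d$ conditions, so $\dim W_i\ge n_i/2$. Points 1 and 3 of Lemma~\ref{tails} show that, under any parameter, functions in $W_i$ have at most a fraction $n^{-2}$ of their squared norm outside the band
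\[
E_i=\{n_i^{1/(2d)}\le|\omega|\le Cn_i\}.
\]
The three bands are separated by factors tending to infinity. On them,
\[
\log\frac{f_\theta}{f_{\theta_0}}(\omega)=F(\log|\omega|)+o\Bigl(\frac{|\theta-\theta_0|}{\log n}\Bigr),\qquad F(y)=A+(\beta-\beta_0)y-(\gamma-\gamma_0)e^y,
\]
where $A=\tau-\tau_0+\beta\log\gamma-\beta_0\log\gamma_0$.

Suppose that $|F(y_i)|\le b$ at one point $y_i=\log|\omega_i|$ from each band. The slopes $\sigma_1,\sigma_2$ of $e^y$ over $[y_1,y_2]$ and $[y_2,y_3]$ satisfy
\[
\sigma_1\le e^{y_2},\qquad\sigma_2\ge(e-1)e^{y_2},\qquad|\beta-\beta_0-(\gamma-\gamma_0)\sigma_i|\le2b.
\]
Subtraction gives $|\gamma-\gamma_0|e^{y_2}\le Cb$. It follows that $|\beta-\beta_0|\le Cb$ and then $|A|\le Cb\log n$, so that $|\theta-\theta_0|\le Cb\log n$. This is impossible if $b=c|\theta-\theta_0|/\log n$ with $c$ small. Therefore $|F|>b$, with constant sign, on one of the bands. Apply the observation to that band.
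\end{proof}

{\bf Remark I}: In particular, two different models ${\cal C}_{2,\lambda,\gamma,\sigma^2}$ induce orthogonal measures on every bounded infinite set. Thus there is no nontrivial analogue for $\delta=2$ of the equivalence condition of \citet{BF}.

\section{Asymptotic properties of the ML estimation}

Let $\bZ_n$ be the vector of observations on $S_n$. Up to a constant, the log-likelihood is
\[
\cL_n(\theta)=-\tfrac12\log\det\Sigma_\theta-\tfrac12\bZ_n'\Sigma_\theta^{-1}\bZ_n.
\]
Let $\hth$ be any measurable global maximizer over $\Theta$. One exists almost surely, because $\tau$ can be profiled out and $\Theta'$ is compact. Probabilities refer to $P_{\theta_0}$. Put $t_n=C(\log n/n)^{1/2}$, with $C$ large.

\begin{theo}\label{cons}
\begin{enumerate}
\item If the model is isotropic of Cauchy type, then for every $d$ and every design, $P\{|\hth-\theta_0|>n^{-1/(20d^2)}\}\le n^{-2}$.
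\item For every model \eqref{model} and regular designs, $P\{|u_n(\hth)|>t_n\}\le n^{-2}$.
\end{enumerate}
In both cases $\hth\to\theta_0$ almost surely.
\end{theo}

\begin{proof}
Outside an event of exponentially small probability,
\begin{equation}\label{chi}
n/2\le\bZ_n'\Sigma_{\theta_0}^{-1}\bZ_n\le2n.
\end{equation}
Maximization in $\tau$ forces $\bZ_n'\Sigma_{\hth}^{-1}\bZ_n=n$. With \eqref{lip} and \eqref{chi}, this implies $|\hat\tau_n-\tau_0|\le Cn$.

Let $\mathcal G_n$ be an $n^{-3}$-net of $\{\theta\in\Theta:|\tau-\tau_0|\le Cn\}$ with at most $n^C$ points, and let $\theta^*$ be a point of the net nearest to $\hth$. By \eqref{lip},
\[
\cL_n(\theta^*)\ge\cL_n(\hth)-C/n\ge\cL_n(\theta_0)-1.
\]
For fixed $\theta$, Markov's inequality for the square root of the likelihood ratio gives
\[
P\{\cL_n(\theta)\ge\cL_n(\theta_0)-1\}\le e^{1/2-H_n(\theta)}.
\]
A union bound over $\mathcal G_n$ shows that, with probability at least $1-n^{-2}$, both \eqref{chi} and $H_n(\theta^*)\le C\log n$ hold. Theorem~\ref{sep} then gives $|\theta^*-\theta_0|\le C(\log n)^{3/2}n^{-1/(18d^2)}$ in the first case, and $|u_n(\theta^*)|\le C(\log n/n)^{1/2}$ in the second. The same bounds hold for $\hth$, and the Borel--Cantelli lemma gives almost sure convergence.
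\end{proof}

We come to the main result. Let $\mathcal I_n(\theta)$ be the Fisher information matrix for $\theta$, and let $\cJ_n$ be the Fisher information matrix for $u$ at $\theta_0$.

\begin{theo}\label{clt}
Assume {\rm(A1)} and {\rm(A2)}, let $\theta_0$ be interior to $\Theta$, and let the designs be regular.
\begin{enumerate}
\item $\cJ_n\ge cnI$. If $\alpha=1$ and either $d=1$ or $M_n$ is bounded, then also $\cJ_n\le CnI$.
\item The model is locally asymptotically normal at $\theta_0$, the ML estimator is asymptotically efficient, and
\[
\mathcal I_n(\theta_0)^{1/2}(\hth-\theta_0)\stackrel{\mathcal D}{\longrightarrow}\mathcal N(0,I).
\]
\item The estimation errors satisfy
\[
\hat\eta_n-\eta_0=O_P(n^{-1/2-1/d}),\qquad\hat\beta_n-\beta_0=O_P(n^{-1/2}),\qquad\hat\tau_n-\tau_0=O_P(n^{-1/2}\log n).
\]
These orders are exact under the additional conditions of Point 1. If $\beta$ is known, the factor $\log n$ disappears.
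\item The statistics $2\{\cL_n(\hth)-\cL_n(\theta_0)\}$ and $(\hth-\theta_0)'\mathcal I_n(\hth)(\hth-\theta_0)$ converge in distribution to $\chi^2_{\dim\theta}$.
\end{enumerate}
\end{theo}

\begin{proof}
Write $\Sigma_0=\Sigma_{\theta_0}$. For a vector $v$, let $A_v=\Sigma_0^{-1/2}(\partial_v\Sigma)\Sigma_0^{-1/2}$, where $\partial_v$ is the derivative in $u$ along $v$ at $u=0$. Then $v'\cJ_nv=\frac12\tr A_v^2$, and $\|A_v\|\le CB_n|v|$ by \eqref{db}.

\emph{Lower bound on the information.} Let $|v|=1$ and take $\theta$ with $u_n(\theta)=v/n$. By \eqref{db},
\[
\Sigma_0^{-1/2}\Sigma_\theta\Sigma_0^{-1/2}=I+A_v/n+O(B_n^2/n^2)
\]
in operator norm. By Theorem~\ref{sep}, at least $cn$ eigenvalues of this matrix differ from $1$ by at least $c/n$. Since $B_n^2=o(n)$, Weyl's inequality shows that $cn$ eigenvalues of $A_v$ have modulus at least $c/2$. Hence $\cJ_n\ge cnI$.

\emph{Upper bound on the information.} Under the additional conditions, $S_n$ has growth order $k\asymp N$. The matrix $A_v$ represents the form $\int|p|^2(\partial_v\log f)f_{\theta_0}$ on $V(S_n)$. For $|v|=1$ and $\omega\in\cA$, the symbol $\partial_v\log f$ is bounded by $C\{1+\log_+(N/|\omega|)\}$ if $|\omega|\ge1$, and by $(\log n)^C$ otherwise.

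For $C\sqrt N\le J\le N$, Point 3 of Lemma~\ref{tails} applies with $t=cJ^2/N$, because $t\log(ek/t)\le2(ekt)^{1/2}$. So on a subspace of codimension at most $J^d$, the form is bounded in modulus by $C\log(eN/J)\|p\|_{\theta_0}^2$. By the min-max principle, the singular values of $A_v$, in decreasing order, satisfy
\begin{equation}\label{sv}
\mathsf s_i\le C\log(en/i)\quad\text{for }i\ge C\sqrt n,\qquad\mathsf s_i\le(\log n)^C\quad\text{for all }i.
\end{equation}
Their squares sum to $O(n)$. This proves Point 1.

\emph{The score.} Regard $\cL_n$ as a function of $u$. Put $\Delta_n=\cJ_n^{-1/2}\nabla\cL_n(0)$, and let $\xi=\Sigma_0^{-1/2}\bZ_n$, a standard Gaussian vector. For $|h|=1$ and $v=\cJ_n^{-1/2}h$,
\[
h'\Delta_n=\tfrac12(\xi'A_v\xi-\tr A_v),\qquad\tfrac12\tr A_v^2=1,\qquad\|A_v\|\le CB_n/\sqrt n\to0.
\]
After diagonalizing $A_v$, Lyapunov's theorem gives $h'\Delta_n\to\mathcal N(0,1)$. Hence $\Delta_n\to\mathcal N(0,I)$ in distribution.

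\emph{The Hessian.} Each entry of $\nabla^2\cL_n(0)+\cJ_n$ has the form $\xi'A\xi-\tr A$ with $\|A\|\le CB_n^2$, so it is $O_P(B_n^2\sqrt n)$. On the ball $|u|\le t_n$ we have $\Sigma_\theta\ge\Sigma_0/2$, since $B_nt_n\to0$. The third derivatives of $\cL_n$ are sums of traces and of quadratic forms in $\Sigma_\theta^{-1/2}\bZ_n$. The matrices involved are products of factors $\Sigma_\theta^{-1/2}(\partial^j\Sigma_\theta)\Sigma_\theta^{-1/2}$ of total order three. By \eqref{db}, the third derivatives are therefore at most $CB_n^3(n+|\xi|^2)$ on the ball. Since $B_n^3t_n\to0$,
\begin{equation}\label{hess}
\sup_{|u|\le t_n}\|\nabla^2\cL_n(u)+\cJ_n\|=O_P(B_n^2\sqrt n+nB_n^3t_n)=o_P(n).
\end{equation}

\emph{Conclusion.} By \eqref{hess} and $\cJ_n\ge cnI$, uniformly for bounded $h$,
\[
\cL_n(\cJ_n^{-1/2}h)-\cL_n(0)=h'\Delta_n-|h|^2/2+o_P(1).
\]
This is local asymptotic normality. By Theorem~\ref{cons}, with probability tending to one $\hat u=u_n(\hth)$ lies in the ball $|u|\le t_n$ and solves the score equation. Then \eqref{hess} gives
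\[
\cJ_n^{1/2}\hat u=\Delta_n+o_P(1).
\]
This expansion says that $\hth$ is regular and attains the bound of the convolution theorem \citep[Chapter 8]{vdV}. The vector $\mathcal I_n(\theta_0)^{1/2}(\hth-\theta_0)$ is obtained from $\cJ_n^{1/2}\hat u$ by a nonrandom orthogonal map, which proves Point 2. Point 3 follows from Point 1 and \eqref{u}.

Finally, the likelihood ratio statistic equals $|\Delta_n|^2+o_P(1)$. By \eqref{db}, the Fisher information for $u$ changes by $O(nB_n^3t_n)=o(n)$ over the ball, so the Wald statistic has the same expansion.
\end{proof}

{\bf Remark II}: For the Cauchy model, Theorems~\ref{cauchy} and~\ref{clt} give $\hat G_n-G_0=O_P(n^{-1/2-1/d})$, $\hat\lambda_n-\lambda_0=O_P(n^{-1/2})$ and
\[
\log(\hat\sigma_n^2/\sigma_0^2)=-\frac{\log n}{2d}(\hat\lambda_n-\lambda_0)+O_P(n^{-1/2}).
\]
This includes the long memory range $\lambda_0\le d$, where the spectral density is unbounded. The data determine $\lambda$ through the power $|\omega|^\beta$ at high frequencies, and not through the pole at the origin.

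\section{Prediction using the estimated model}

Let $s_0\in D\setminus S_n$. The site $s_0$ may depend on $n$ and may be far from the design, so extrapolation is included. Denote by $\widehat Z_n(\theta)$ the kriging predictor of $Z(s_0)$ under $P_\theta$, and by $v_n(\theta)$ its error variance under $P_\theta$. Given the data, the true mean square error of the plug-in predictor is
\[
{\rm MSE}_n=v_n(\theta_0)+\{\widehat Z_n(\hth)-\widehat Z_n(\theta_0)\}^2.
\]

\begin{theo}\label{pred}
Assume {\rm(A1)} and {\rm(A2)}, and let the designs be regular.
\begin{enumerate}
\item For every $s_0\in D\setminus S_n$, with probability at least $1-2n^{-2}$,
\[
\frac{{\rm MSE}_n}{v_n(\theta_0)}\le1+\frac{CB_n^2\log^2n}n,\qquad\Bigl|\frac{v_n(\hth)}{{\rm MSE}_n}-1\Bigr|\le CB_n\Bigl(\frac{\log n}n\Bigr)^{1/2}.
\]
Both error terms tend to zero, and the constants do not depend on $s_0$.
\item Fix $\eta\ne\eta_0$, and let $\theta=(\tau,\beta,\eta)\in\Theta$, where $\tau$ and $\beta$ are nonrandom and may depend on $n$. Order $S_n$ in any way. Let ${\rm KL}_j$ be the expected Kullback--Leibler divergence from the true conditional law of $Z(s_j)$ given $Z(s_1),\dots,Z(s_{j-1})$ to its conditional law under $P_\theta$. Then $n^{-1}\sum_j{\rm KL}_j\ge c|\eta-\eta_0|n^{1/d}$ for large $n$.
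\end{enumerate}
\end{theo}

\begin{proof}
Suppose that $e^{-\epsilon}\Sigma_\theta\le\Sigma_{\theta'}\le e^\epsilon\Sigma_\theta$ on $S_n\cup\{s_0\}$, with $\epsilon\le1$. The variational definition of the kriging variance gives $|\log\{v_n(\theta')/v_n(\theta)\}|\le\epsilon$. Let $X$ and $X'$ be the errors of the two predictors, and put $Y=X'-X$, a linear function of $\bZ_n$. Since $E_\theta XY=E_{\theta'}X'Y=0$,
\[
E_\theta Y^2=E_\theta X'Y-E_{\theta'}X'Y\le(e^\epsilon-1)(E_\theta X'^2\,E_\theta Y^2)^{1/2}.
\]
As $E_\theta X'^2\le e^{2\epsilon}v_n(\theta)$, we obtain
\begin{equation}\label{pert}
E_\theta\{\widehat Z_n(\theta')-\widehat Z_n(\theta)\}^2\le C\epsilon^2v_n(\theta).
\end{equation}

Work on the event in the proof of Theorem~\ref{cons}. On it, \eqref{chi} holds and both $|u_n(\hth)|$ and $|u_n(\theta^*)|$ are at most $t_n$. By \eqref{db}, the hypothesis above holds with $\epsilon=CB_nt_n$ for $\theta_0$ and any $\theta'$ with $|u_n(\theta')|\le t_n$. This gives $|v_n(\hth)/v_n(\theta_0)-1|\le CB_nt_n$.

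Next apply \eqref{pert} and a Gaussian tail bound to each such $\theta'$ in the net $\mathcal G_n$. Outside a further event of probability $n^{-2}$,
\[
\{\widehat Z_n(\theta^*)-\widehat Z_n(\theta_0)\}^2\le CB_n^2t_n^2(\log n)\,v_n(\theta_0).
\]
By \eqref{lip}, the pair $\theta^*,\hth$ satisfies the hypothesis with $\epsilon=Cn^{-2}$. So $\widehat Z_n(\hth)-\widehat Z_n(\theta^*)=w'\bZ_n$, where $w'\Sigma_0w\le Cn^{-4}v_n(\theta_0)$. By the Cauchy--Schwarz inequality and \eqref{chi}, its square is at most $Cn^{-3}v_n(\theta_0)$. Point 1 follows.

For Point 2, the chain rule shows that $\sum_j{\rm KL}_j$ is the divergence between the two laws of $\bZ_n$. By Jensen's inequality it is at least $2H_n(\theta)$. Now use Theorem~\ref{sep} with $|u|\ge N|\eta-\eta_0|$.
\end{proof}

Point 1 implies that plug-in prediction intervals have asymptotically exact coverage, conditionally on the data. Point 2 contrasts with the case $d/2<\delta<2$, where a wrong scale can be compensated by adjusting the variance \citep{BF}.

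\section{An illustration: the asymptotic covariance on the line}

Let $d=1$ and let the model be isotropic of Cauchy type. Suppose that the empirical distribution of $S_n$ converges weakly to a probability measure $\mu$, which may be singular. Define
\[
\rho(x)=\frac\pi{\gamma_0}\int\sech\frac{\pi(x-s)}{\gamma_0}\,\mu(ds),\qquad\Omega=\{(x,y)\in\R^2:|y|<\rho(x)\}.
\]
The region $\Omega$ has area $2\pi$. The proof below shows that the data resolve the process near position $x$ up to frequency $n\rho(x)$. It uses the familiar coherent state approach to Szeg\H o type limit theorems.

\begin{theo}\label{line}
Let $\theta_0$ be interior to $\Theta$, and put $g(y)=(1,\log(\gamma_0|y|),-|y|)'$. Then
\[
\frac{\cJ_n}n\to\cJ:=\frac1{4\pi}\iint_\Omega g(y)g(y)'\,dx\,dy,\qquad\sqrt n\,u_n(\hth)\stackrel{\mathcal D}{\longrightarrow}\mathcal N(0,\cJ^{-1}).
\]
In particular, for the model ${\cal C}_{2,\lambda,\gamma,\sigma^2}$, the variables $n^{3/2}(\hat\gamma_n-\gamma_0)$ and $n^{1/2}(\hat\lambda_n-\lambda_0)$ are asymptotically normal with variances $(\cJ^{-1})_{33}$ and $4(\cJ^{-1})_{22}$.
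\end{theo}

\begin{proof}
Take $\tau_0=0$, and write $f,\gamma,\beta$ for the true values. Let $\Pi$ be the orthogonal projection of $L^2(\R)$ onto $f^{1/2}V(S_n)$, and put
\[
\phi_{x,y}(\omega)=(\pi n)^{-1/4}\exp\{i\omega x-(\omega-ny)^2/(2n)\}.
\]
Every finite rank operator $T$ satisfies $\tr T=\frac n{2\pi}\iint\langle T\phi_{x,y},\phi_{x,y}\rangle\,dx\,dy$. In particular,
\begin{equation}\label{mass}
\iint\|\Pi\phi_{x,y}\|^2\,dx\,dy=2\pi.
\end{equation}

We claim that $\|\Pi\phi_{x,y}\|\to1$ if $0<|y|<\rho(x)$. By symmetry let $y>0$, and put $p(\omega)=(\gamma ny)^{-\beta/2}e^{\gamma\omega/2}\phi_{x,y}(\omega)$. The ratio $pf^{1/2}/\phi_{x,y}$ tends to $1$ uniformly on $|\omega-ny|\le n^{2/3}$, and the Gaussian factor makes the other frequencies negligible. So $pf^{1/2}-\phi_{x,y}\to0$ in $L^2(\R)$, and it suffices to show that the distance from $p$ to $V(S_n)$ in $L^2(f)$ tends to zero.

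Fix a small $\epsilon>0$ and put $z(s)=s-i(\gamma/2-\epsilon)$. Fourier inversion of a Gaussian gives
\[
p(\omega)=\int\psi(s)e^{i\omega z(s)}ds,\qquad|\psi(s)|\le n^C\exp\{n\epsilon y+n\epsilon^2/2-n(s-x)^2/2\}.
\]
The residual $R(z)$ of Lemma~\ref{approx} is bounded by a constant $C_\epsilon$ in the strip $|{\rm Im}\,z|<b:=\gamma/2-\epsilon^2$. So \eqref{blaschke} holds with this $b$, with $\ell=1$ and with $C_\epsilon$ in place of $e^{Cm}$. For $|w_2|<\pi/4$,
\[
-\log|\tanh(w_1+iw_2)|={\rm artanh}\,\frac{\cos2w_2}{\cosh2w_1}\ge\frac{\cos2w_2}{\cosh2w_1}.
\]
Hence, uniformly in $s$,
\[
\log\frac{\|R(z(s))\|_{\theta_0}}{C_\epsilon}\le-\sin\frac{\pi(\epsilon-\epsilon^2)}{2b}\sum_{j=1}^n\sech\frac{\pi(s-s_j)}{2b}\le-n\epsilon\{\rho(s)-C\epsilon-o(1)\}.
\]
Since $\rho$ is Lipschitz, $\epsilon|\rho(s)-\rho(x)|\le C\epsilon^2+(s-x)^2/4$. The distance from $p$ to $V(S_n)$ is thus at most $C_\epsilon n^C\exp[-n\epsilon\{\rho(x)-y-C\epsilon-o(1)\}]$. This tends to zero if $\epsilon$ is small, which proves the claim.

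By the claim and \eqref{mass}, $\iint_{\Omega^c}\|\Pi\phi_{x,y}\|^2\to0$. Let $h_1,h_2$ be bounded piecewise continuous functions, acting as multiplication by $h_i(\omega/n)$. The quantity $\langle\Pi h_1\Pi h_2\Pi\phi_{x,y},\phi_{x,y}\rangle$ is bounded by $C\|\Pi\phi_{x,y}\|^2$, and it tends to $h_1(y)h_2(y)$ almost everywhere on $\Omega$. Therefore
\begin{equation}\label{szego}
\frac1n\tr(\Pi h_1\Pi h_2\Pi)\to\frac1{2\pi}\iint_\Omega h_1(y)h_2(y)\,dx\,dy.
\end{equation}

The entries of $\cJ_n$ are $\frac12\tr\{\Pi(\partial_{u_i}\log f)\Pi(\partial_{u_j}\log f)\Pi\}$. Uniformly on $\epsilon\le|\omega|/n\le C$, we have $\nabla_u\log f(\omega)-g(\omega/n)\to0$. For large $C$, the frequencies $|\omega|>Cn$ are negligible by Lemma~\ref{tails}. Consider finally the symbols restricted to $|\omega|<\epsilon n$. Their compressions satisfy \eqref{sv}, with the same proof. By Point 3 of Lemma~\ref{tails}, all but $C\sqrt\epsilon\,n$ of their singular values are $O(n^{-1})$. So their squared Hilbert--Schmidt norms are at most $Cn\sqrt\epsilon\log^2(1/\epsilon)+o(n)$.

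Apply \eqref{szego} to the truncated symbols and let $\epsilon\to0$. This gives $\cJ_n/n\to\cJ$, and Theorem~\ref{clt} completes the proof.
\end{proof}

The limit can be written as $\cJ=\frac12E\,g(Y)g(Y)'$, where $Y$ is the second coordinate of a uniform point of $\Omega$. As an example, suppose that the sites collapse to a point, at any speed. Then $\gamma_0|Y|$ has the law of $\pi U_1\cos(\pi U_2/2)$, with $U_1,U_2$ independent and uniform on $[0,1]$. The asymptotic variance of $n^{3/2}(\hat\gamma_n/\gamma_0-1)$ is
\[
2\Bigl\{\frac{\pi^2}6-1-\frac{(2\log2-1/2)^2}{1+\pi^2/12}\Bigr\}^{-1}\approx9.35.
\]
It drops to $2/(\pi^2/6-1)\approx3.10$ when $\lambda$ is known. Neither value depends on $\lambda_0$.

\section{Concluding Remarks}

For the analytic models \eqref{model} and regular designs, the usual practice is asymptotically correct on a fixed domain. One may maximize the likelihood over all parameters, build confidence regions from the Fisher information, and krige with the fitted model. This settles the case $\delta=2$ of the GC family for such designs. Its behaviour is opposite to that found by \citet{BF} for $d/2<\delta<2$: every parameter is estimable, the scale most precisely of all, and the scale must be estimated for prediction to be reliable.

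Three limitations should be kept in mind. First, for $d\ge2$ we prove consistency in the isotropic Cauchy model for all designs, but asymptotic normality only under (D1) and (D2). We do not know whether these conditions can be dropped, and the exponent $1/12$ is not claimed to be sharp. Second, the degree $\alpha$ is known. For the GC family this means that $\delta=2$ is fixed, and the joint estimation of $\delta$ at this boundary point remains open. Third, the observations are exact. The covariance matrices are then extremely ill conditioned, so evaluating the likelihood for large $n$ requires high precision arithmetic. The results of \citet{QBL} for the squared exponential model suggest that a fixed nugget would replace our polynomial rates by logarithmic ones. The transition between the two regimes, as the nugget tends to zero with $n$, is a natural next question.

\begin{thebibliography}{99}
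\small
\bibitem[Bevilacqua and Faouzi(2019)]{BF} Bevilacqua, M. and Faouzi, T. (2019). Estimation and prediction of Gaussian processes using generalized Cauchy covariance model under fixed domain asymptotics. \emph{Electron. J. Stat.} 13, 3025--3048. arXiv:1712.09957.
\bibitem[Bevilacqua et al.(2019)]{BFFP} Bevilacqua, M., Faouzi, T., Furrer, R. and Porcu, E. (2019). Estimation and prediction using generalized Wendland covariance functions under fixed domain asymptotics. \emph{Ann. Statist.} 47, 828--856.
\bibitem[Castruccio(2026)]{Cas} Castruccio, S. (2026). Efficient estimation for Gaussian fields under infill asymptotics: a unified theory. arXiv:2612.19977.
\bibitem[Du et al.(2009)]{DZM} Du, J., Zhang, H. and Mandrekar, V. S. (2009). Fixed-domain asymptotic properties of tapered maximum likelihood estimators. \emph{Ann. Statist.} 37, 3330--3361.
\bibitem[Gneiting and Schlather(2004)]{GS} Gneiting, T. and Schlather, M. (2004). Stochastic models that separate fractal dimension and the Hurst effect. \emph{SIAM Rev.} 46, 269--282.
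\bibitem[Kaufman and Shaby(2013)]{KS} Kaufman, C. G. and Shaby, B. A. (2013). The role of the range parameter for estimation and prediction in geostatistics. \emph{Biometrika} 100, 473--484.
\bibitem[Loh(2026)]{Loh} Loh, W.-L. (2026). Consistent estimation for a Gaussian random field with squared exponential covariance using scattered data under fixed-domain asymptotics. \emph{Electron. J. Stat.} 20.
\bibitem[Loh and Lam(2000)]{LL} Loh, W.-L. and Lam, T.-K. (2000). Estimating structured correlation matrices in smooth Gaussian random field models. \emph{Ann. Statist.} 28, 880--904.
\bibitem[Madych and Nelson(1992)]{MN} Madych, W. R. and Nelson, S. A. (1992). Bounds on multivariate polynomials and exponential error estimates for multiquadric interpolation. \emph{J. Approx. Theory} 70, 94--114.
\bibitem[Mardia and Marshall(1984)]{MM} Mardia, K. V. and Marshall, R. J. (1984). Maximum likelihood estimation of models for residual covariance in spatial regression. \emph{Biometrika} 71, 135--146.
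\bibitem[Nazarov(1993)]{Naz} Nazarov, F. L. (1993). Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type. \emph{Algebra i Analiz} 5(4), 3--66.
\bibitem[Putter and Young(2001)]{PY} Putter, H. and Young, G. A. (2001). On the effect of covariance function estimation on the accuracy of kriging predictors. \emph{Bernoulli} 7, 421--438.
\bibitem[Qaqish et al.(2026)]{QBL} Qaqish, A., Banerjee, S. and Li, D. (2026). Sharp asymptotic theory of maximum likelihood estimation for Gaussian processes with an RBF kernel. arXiv:2610.10080.
\bibitem[Qaqish and Li(2025)]{QL} Qaqish, A. and Li, D. (2025). Identifiability for Gaussian processes with holomorphic kernels. \emph{International Conference on Learning Representations}.
\bibitem[Rasmussen and Williams(2006)]{RW} Rasmussen, C. E. and Williams, C. K. I. (2006). \emph{Gaussian Processes for Machine Learning}. MIT Press.
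\bibitem[Simas and Wallin(2026)]{SW} Simas, A. B. and Wallin, J. (2026). Local asymptotic normality for spectral-tail likelihoods under fixed-domain sampling. arXiv:2610.09105.
\bibitem[Stein(1988)]{Stein88} Stein, M. L. (1988). Asymptotically efficient prediction of a random field with a misspecified covariance function. \emph{Ann. Statist.} 16, 55--63.
\bibitem[Stein(1999)]{Stein99} Stein, M. L. (1999). \emph{Interpolation of Spatial Data: Some Theory for Kriging}. Springer.
\bibitem[van der Vaart(1998)]{vdV} van der Vaart, A. W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.
\bibitem[Wang and Loh(2011)]{WL} Wang, D. and Loh, W.-L. (2011). On fixed-domain asymptotics and covariance tapering in Gaussian random field models. \emph{Electron. J. Stat.} 5, 238--269.
\bibitem[Wong and Shen(1995)]{WS} Wong, W. H. and Shen, X. (1995). Probability inequalities for likelihood ratios and convergence rates of sieve MLEs. \emph{Ann. Statist.} 23, 339--362.
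\bibitem[Xu and Stein(2017)]{XS} Xu, W. and Stein, M. L. (2017). Maximum likelihood estimation for a smooth Gaussian random field model. \emph{SIAM/ASA J. Uncertain. Quantif.} 5, 138--175.
\bibitem[Yomdin(2011)]{Yom} Yomdin, Y. (2011). Remez-type inequality for discrete sets. \emph{Israel J. Math.} 186, 45--60. arXiv:0911.1937.
\bibitem[Zhang(2004)]{Zhang} Zhang, H. (2004). Inconsistent estimation and asymptotically equal interpolations in model-based geostatistics. \emph{J. Amer. Statist. Assoc.} 99, 250--261.
\end{thebibliography}

\end{document}
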